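\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\fG}{\mathsf{G}}
\newcommand{\fT}{\mathsf{T}}
\newcommand{\fL}{\mathsf{L}}
\newcommand{\fS}{\mathsf{S}}
\newcommand{\fU}{\mathsf{U}}
\newcommand{\fC}{\mathsf{C}}
\newcommand{\fJ}{\mathsf{J}}
\newcommand{\fM}{\mathsf{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\infl}{infl}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
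\numberwithin{equation}{section}

\begin{document}

\title{Depth-zero base change for tamely ramified cyclic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the base change transfer of Deligne--Lusztig functions on parahoric subgroups, for any connected reductive group and any tamely ramified cyclic extension of $p$-adic fields. We deduce the conjecture of Adler and Lansky that such base change is compatible with the lifting of depth-zero types. No restriction is placed on $p$ or on the size of the residue field.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $E/F$ be a cyclic extension of $p$-adic fields, and $\ul G$ a connected reductive $F$-group. Base change is expected to send $L$-packets of $G=\ul G(F)$ to $L$-packets of $\wt G=\ul G(E)$. For tempered packets it is characterized by Shintani's identity between a stable character of $G$ and a twisted character of $\wt G$. This identity does not say how to build the lifted representations. A representation of depth zero is built from a representation $\sigma$ of the finite reductive quotient $\fG_x$ of a parahoric subgroup $G_x$, and one wants to know which representations of the corresponding group $\wt\fG_x$ occur in the lift.

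Adler and Lansky answered this question for unitary groups in three variables, first in the unramified case~\cite{AL1} and then in the ramified case~\cite{AL2}. They did so by listing all depth-zero packets and their lifts, under restrictions on the residue field and an assumption that certain liftings preserve depth. When $E/F$ is ramified, $\wt\fG_x$ is not obtained from $\fG_x$ by extending scalars, so Shintani's lifting for finite groups is not available. They replaced it with a lifting $\sigma\mapsto\ell(\sigma)$ whose values are Lusztig series. They conjectured that base change is compatible with $\ell$ for every $\ul G$ and every tamely ramified cyclic extension \cite[Conjecture~1.3]{AL2}. The purpose of this paper is to prove that conjecture.

For unramified $E/F$, the basic tool is Kottwitz's fundamental lemma for unit elements~\cite{Kot}. Haines~\cite{Hai} and Li~\cite{Li} have proved fundamental lemmas for the centers of principal series blocks, again for unramified $E/F$. Lust and Stevens~\cite{LS} study depth-zero packets of classical groups for odd $p$. For large $p$, Waldspurger~\cite{Wal} has shown that ordinary endoscopy preserves depth zero, and Oi~\cite{Oi} has proved twisted character identities for certain toral supercuspidal packets. Cotner and Feng~\cite{Cot,CF} study base change on the side of parameters, by modular methods rather than through character identities.

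We make no assumption on $\ul G$, which need not be quasisplit or tamely ramified, and none on the residue field. The degree of $E/F$ may be divisible by $p$. We do need $F$ to have characteristic zero, in order to use~\cite{Art} and~\cite{HKW}. We do not construct $L$-packets. As in~\cite{AL1,AL2}, we take the character identity as given and determine what it implies about types.

In \S\ref{sec:prelim} we fix notation, define base change and the lifting $\ell$, and prove two descent lemmas. In \S\ref{sec:green} we compare Green functions on inner forms. In \S\ref{sec:bc} we use this to prove the following fundamental lemma. Here $\eps$ generates $\Gal(E/F)$, and $\N$ is the norm map.

\begin{thm}
\label{thm:transfer}
Let $E/F$ be tamely ramified and cyclic. Let $\ul\fT$ be a maximal torus of $\ul\fG_x$, let $\wt{\ul\fT}$ be its centralizer in $\wt{\ul\fG}_x$, and let $\tilde\theta$ be an $\eps$-invariant character of $\wt\fT$. Then the twisted Deligne--Lusztig character $R_{\wt\fT\eps}\tilde\theta$, inflated to $\wt G_x\eps$, matches the inflation to $G_x$ of
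$$
\sum_{\theta\,:\,\theta\circ\N=\tilde\theta}R_\fT\theta .
$$
\end{thm}

A special case is an explicit transfer for the unit element of the spherical Hecke algebra of $\wt G$ (Corollary~\ref{cor:unit}). This extends Kottwitz's theorem to tamely ramified extensions. In \S\ref{sec:types} we deduce our main result.

\begin{thm}
\label{thm:main}
Let $E/F$ be tamely ramified and cyclic, and let $\Pi$ and $\wt\Pi$ be finite sets of irreducible representations of $G$ and $\wt G$. Suppose that some linear combination of twisted characters of members of $\wt\Pi$ is a base change of $\sum_{\pi\in\Pi}a_\pi\Theta_\pi$, where all $a_\pi>0$. If $\pi\in\Pi$ contains $(G_x,\infl(\sigma))$, then some $\tilde\pi\in\wt\Pi$ contains $(\wt G_x,\infl(\tilde\sigma))$ with $\tilde\sigma\in\ell(\sigma)$.
\end{thm}

The stable character of a tempered $L$-packet should have positive coefficients, namely the dimensions of the representations of its component group. Non-tempered packets are treated in \S\ref{sub:nontempered}. When $\wt\Pi$ has one element, as for general linear and unitary groups, the theorem shows that the lift has depth zero and identifies its Lusztig series. In particular, the preservation of depth zero under base change, assumed in~\cite{AL1}, is a consequence. The analogous statement in positive depth is easier, and is given in \S\ref{sub:positive}.

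Finally, \S\ref{sec:shintani} contains a result on finite groups. It enters the proof of Theorem~\ref{thm:transfer} only when $p$ divides $[E:F]$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{General notation and facts}
Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $k$ of order $q$. Let $E/F$ be tamely ramified and cyclic of degree $d$. Fix a generator $\eps$ of $\Gamma=\Gal(E/F)$ that induces the Frobenius automorphism on the residue field of $E$. The choice of generator does not affect the notion of base change \cite[\S3.1]{AL2}.

Algebraic groups are underlined, and their groups of rational points are not. A tilde denotes restriction of scalars from $E$ to $F$, so $\eps$ is an $F$-automorphism of $\wt{\ul G}$. We regard twisted characters as functions on the coset $\wt G\eps$ of $\wt G\rtimes\Gamma$.

For a point $x$ of the extended building $\B(G)$, let $G_x$ be the parahoric subgroup, $G_{x+}$ its pro-$p$-radical, and $\ul\fG_x$ the connected reductive $k$-group with $\fG_x=G_x/G_{x+}$. Functions on $\fG_x$ are inflated to $G_x$ without comment. If $f$ is a function on a compact group or on a coset of one, then $[f]$ denotes the measure $f(g)\,dg$, where $dg$ is the invariant measure of mass one. An element $g$ of a profinite group with an open pro-$p$ subgroup has a Jordan decomposition $g=g_sg_u$. Here $g_s$ has finite order prime to $p$, and $g_u$ is a $p$-element, that is, topologically unipotent.

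Let $\alpha$ be an automorphism of a connected reductive $F$-group $\ul L$, of finite order prime to $p$, and let $\ul C=(\ul L^\alpha)^\circ$. Then $\B(C)=\B(L)^\alpha$, and the parahoric group scheme of $\ul C$ at a point $x$ is the identity component of the $\alpha$-fixed points of that of $\ul L$ (see \cite{Pra} or \cite[Chapter~12]{KP}). Hence
\begin{equation}
\label{eq:BT}
C_{x+}=(L_{x+})^\alpha,\qquad \ul\fC_x=(\ul\fL_x^\alpha)^\circ .
\end{equation}
Together with unramified descent, this gives $\ul\fG_x=(\wt{\ul\fG}{}_x^\eps)^\circ$ for $x\in\B(G)$.

\subsection{Base change and matching}
\label{sub:matching}
Let $\cc=\cc_G$ be the set of $F$-points of the geometric invariant theory quotient of $\ul G$ by conjugation, and let $\chi\colon G\to\cc$ be the natural map. Inner forms have the same $\cc$. Two strongly regular elements are stably conjugate exactly when they have the same image in $\cc$. For $\eta\in\wt G\eps$, the conjugacy class of the norm $\eta^d\in\ul G(E)$ is $\eps$-stable, and so defines a point $\tilde\chi(\eta)\in\cc$.

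Two compactly supported measures, each on $G$, on an inner form of $G$, or on $\wt G\eps$, \emph{match} if they have the same image on $\cc$. Two functions $f,f'$ on compact open subgroups or their cosets match if $[f]$ and $[f']$ do. By the Weyl integration formula, this is the usual matching of stable (twisted) orbital integrals.

Let $\Theta$ be a finite linear combination of irreducible characters of $G$, and $\wt\Theta$ one of twisted characters of $\wt G$. We call $\wt\Theta$ a \emph{base change} of $\Theta$ if there is a function $\Phi$ on the strongly regular part of $\cc$ with
$$
\Theta=\Phi\circ\chi,\qquad \wt\Theta=\Phi\circ\tilde\chi .
$$
If norms always exist in $G$, for instance if $\ul G$ is quasisplit, this says that $\Theta$ is stable and $\wt\Theta(\delta\eps)=\Theta(\N\delta)$, which is the definition in \cite{AL1,AL2}. Characters and twisted characters are locally integrable~\cite{Clo}. Therefore $\Theta$ and $\wt\Theta$ have equal integrals against matching functions.

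\subsection{Tori}
\label{sub:tori}
A maximal $F$-torus $\ul T\subset\ul G$ is \emph{maximally unramified} if it is the centralizer of its largest unramified subtorus $\ul T^\ur$. Let $\A(T)$ be the set of points of $\B(G)$ that lie in the apartment of $\ul T^\ur$ over the maximal unramified extension of $F$. For $x\in\A(T)$, the group $T\cap G_x$ is the parahoric subgroup $T_0$ of $T$, and its reductive quotient $\ul\fT$ is a maximal torus of $\ul\fG_x$. Every maximal $k$-torus of $\ul\fG_x$ arises in this way, from a torus that is unique up to $G_{x+}$-conjugacy \cite[\S2]{DeB}. We identify $\fT$ with the group of elements of $T_0$ of order prime to $p$, so that $T_0=\fT\times T_{0+}$.

The torus $\wt{\ul T}$ is maximally unramified in $\wt{\ul G}$, and $x\in\A(\wt T)$. Its reductive quotient $\wt{\ul\fT}$ is the centralizer of $\ul\fT$ in $\wt{\ul\fG}_x$. A generic cocharacter of $\ul\fT$ therefore defines an $\eps$-stable Borel subgroup containing $\wt{\ul\fT}$, over $\bar k$. The norm $\N(t)=(t\eps)^d$ is a homomorphism $\wt\fT\to\fT$.

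\subsection{Deligne--Lusztig characters}
\label{sub:DL}
Let $\ul\fL$ be a connected reductive $k$-group with Frobenius map $\Fr$, on which a finite cyclic group $\langle\eps\rangle$ acts. Let $\ul\fS$ be an $\eps$-stable maximal $k$-torus, contained in an $\eps$-stable Borel subgroup with unipotent radical $\ul\fU$. Put
$$
Y=\{y\in\ul\fL: y^{-1}\Fr(y)\in\Fr(\ul\fU)\}.
$$
For $g\in\fL\eps$ and $\tau\in\fS\eps$, let $\Lambda_\tau(g)=\Lambda^\fL_\tau(g)$ be the Lefschetz number of $y\mapsto gy\tau^{-1}$ on $H_c^*(Y)$. It is an integer, and it depends only on the $\fL$-class of $g$ and the $\fS$-class of $\tau$. For an $\eps$-invariant character $\theta$ of $\fS$, put
\begin{equation}
\label{eq:R}
R_{\fS\eps}\theta=\frac1{|\fS|}\sum_{t\in\fS}\theta(t)\Lambda_{t\eps}.
\end{equation}
This is the restriction to $\fL\eps$ of the character of a virtual representation $\sum(-1)^iH^i_c(Y)_\theta$ of $\fL\rtimes\langle\eps\rangle$; see~\cite{DM2}. As a representation of $\fL$, each $H^i_c(Y)_\theta$ lies in the rational Lusztig series of $(\fS,\theta)$ \cite[\S9]{BR}.

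If $\eps=1$, we recover the characters $R_\fS\theta$ of~\cite{DL}. Then $\Lambda_t=\sum_\theta\overline{\theta(t)}R_\fS\theta$, and $\Lambda_1=|\fS|Q_\fS$, where $Q_\fS$ is the Green function, extended by zero off the unipotent set.

The following is a form of the character formula of~\cite{DL,DM2}.

\begin{lem}
\label{lem:char}
Let $\ul\fC=(\ul\fL^{\tau_s})^\circ$. Then
$$
\Lambda^\fL_\tau(g)=\sum_{h\in\fL/\fC,\ h^{-1}g_sh=\tau_s}\Lambda^\fC_{\tau_u}(h^{-1}g_uh),
$$
where $\Lambda^\fC_{\tau_u}$ is formed using $(\ul\fS^{\tau_s})^\circ$ and $\ul\fU^{\tau_s}$, and is extended by zero off $\fC\tau_u$. In particular, $\Lambda_\tau(g)=0$ unless $g_s$ is conjugate to $\tau_s$.
\end{lem}

\begin{proof}
By \cite[Theorem~3.2]{DL}, the left side is the Lefschetz number of $(g_u,\tau_u)$ on $\{y\in Y:y^{-1}g_sy=\tau_s\}$. For such $y$, the element $y^{-1}\Fr(y)$ lies in $\Fr(\ul\fU)^{\tau_s}$. This group is connected, so it is contained in $\ul\fC$. By Lang's theorem, the fixed set is the disjoint union of the translates $hY^\fC$, where $Y^\fC$ is the variety attached to $\ul\fC$ and $h$ is as in the sum. Such a translate is stable under $(g_u,\tau_u)$ exactly when $h^{-1}g_uh\in\fC\tau_u$.
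\end{proof}

\subsection{Lifting for finite groups}
\label{sub:lifting}
Suppose that an irreducible representation $\sigma$ of $\fG_x$ occurs in $R_\fT\theta$. Then $\ell(\sigma)$ is the rational Lusztig series of $\wt\fG_x$ attached to $(\wt\fT,\theta\circ\N)$. It depends only on the rational series of $\sigma$ (see \cite[\S3.2]{AL2} and~\cite{AL3}).

We recall the reason. Regard $\theta$ as a character of $X_*(\ul\fT)$, and let $W^\circ(\theta)$ be generated by the reflections $s_\alpha$ with $\theta(\alpha^\vee)=1$. Two pairs $(\fT,\theta)$ and $(\fT',\theta')$ define the same rational series if and only if some $g\in\ul\fG_x(\bar k)$ carries the first to the second and $g^{-1}\Fr(g)$ maps into $W^\circ(\theta)$. So one needs $W^\circ(\theta)\subset W^\circ(\theta\circ\N)$. This holds because each reflection $s_\alpha$ for $\ul\fG_x$ is the product of the reflections in an $\eps$-orbit of orthogonal roots $\beta$ of $\wt{\ul\fG}_x$, and $\N(\beta^\vee)\in\mathbb Z\alpha^\vee$.

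\subsection{Two descent lemmas}
Let $\ul T$ and $x$ be as in \S\ref{sub:tori}. In the first lemma, $E=F$ is allowed.

\begin{lem}
\label{lem:descent}
Let $\tau\in\wt\fT\eps\subset\wt G_x\eps$, and let $\ul C=(\wt{\ul G}{}^{\tau_s})^\circ$. For every continuous function $\varphi$ on $\wt G_x\eps$ that is invariant under conjugation by $\wt G_x$,
$$
\int_{\wt G_x\eps}\varphi(\eta)\Lambda_\tau(\eta)\,d\eta
=\int_{C_x\tau_u}\varphi(\tau_s\eta)\Lambda^{\fC_x}_{\tau_u}(\eta)\,d\eta .
$$
\end{lem}

\begin{proof}
We may assume that $\varphi$ is constant on the cosets of an open subgroup $P\subset\wt G_{x+}$ that is normal in $\wt G_x\rtimes\Gamma$, and we work modulo $P$. By the Schur--Zassenhaus theorem, two elements of order prime to $p$ that agree modulo the $p$-group $\wt G_{x+}/P$ are conjugate under that group. By coprimality, the centralizer of $\tau_s$ in $\wt G_{x+}/P$ is the image of $(\wt G_{x+})^{\tau_s}$, which is $C_{x+}$ by~\eqref{eq:BT}.

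It follows that the formula of Lemma~\ref{lem:char} remains true when $\wt\fG_x$ and $\fC_x$ are replaced by the images of $\wt G_x$ and $C_x$ modulo $P$. Since $\Lambda^{\fC_x}_{\tau_u}$ is supported on $p$-elements, the formula says that $\Lambda_\tau$ is induced from the function $\tau_s\eta\mapsto\Lambda^{\fC_x}_{\tau_u}(\eta)$ on $\tau_sC_x\tau_u$. Now apply Frobenius reciprocity.
\end{proof}

Let $\ul\fL$ be any connected $k$-group, $k'/k$ an extension of degree $m$, and $\eps$ the Frobenius automorphism of $\ul\fL(k')$. For $\delta\in\ul\fL(k')$, write $\delta=y^{-1}\Fr(y)$, and let $\Sh(\delta\eps)$ be the conjugacy class in $\fL$ of
$$
y(\delta\eps)^my^{-1}=\Fr^m(y)y^{-1}.
$$
This is Shintani's bijection from the $\ul\fL(k')$-classes in $\ul\fL(k')\eps$ to the classes in $\fL$. It is functorial and preserves the orders of centralizers \cite{DM1}. The next lemma is the argument of Kottwitz~\cite{Kot}.

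\begin{lem}
\label{lem:kottwitz}
Suppose that $E/F$ is unramified, and let $\mathcal G$ be a smooth affine $\OK_F$-model of $\ul G$ with connected fibers. Every locally constant class function $f$ on $\mathcal G(\OK_F)$ matches the function $f\circ\Sh$ on $\mathcal G(\OK_E)\eps$.
\end{lem}

\begin{proof}
Each $\mathcal G(\OK_F/\mathfrak p_F^i)$ is the group of points of a connected $k$-group, so $f\circ\Sh$ makes sense. Let $\varphi$ be a locally constant function on $\cc$. If $\eta$ and $\gamma$ have corresponding classes modulo $\mathfrak p_F^i$, then $\eta^d$ is congruent modulo $\mathfrak p_F^i$ to a conjugate of $\gamma$ by an integral point of $\mathcal G$ over an unramified extension. For large $i$ this forces $\varphi(\tilde\chi(\eta))=\varphi(\chi(\gamma))$. Corresponding classes have the same measure, so the two integrals of $\varphi$ agree.
\end{proof}

\section{Green functions on inner forms}
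\label{sec:green}

Let $\ul T$ be maximally unramified in $\ul G$, and let $x\in\A(T)$. Define a measure on $G_x$ by
$$
\nu_T^G=[\Lambda_1]=[\,|\fT|Q_\fT\,].
$$
It has mass one, because $R_\fT\theta$ contains the trivial character once if $\theta=1$ and not at all otherwise. Let $\ul Z$ be the center of $\ul G$. A Galois cocycle $z$ with values in $\ul T/\ul Z$ defines an inner form $\ul G_z$, which again contains $\ul T$ as a maximally unramified torus.

\begin{prop}
\label{prop:green}
The measures $\nu_T^G$ and $\nu_T^{G_z}$ match, for any choices of the points used to define them.
\end{prop}

For unramified tori and large $p$, this is due to Kazhdan and Varshavsky~\cite{KV}; see also~\cite{DR}. We need it without restrictions, so we give a proof. The proof borrows three ideas. Averaging by Hecke operators to obtain stability is due to Fu~\cite{Fu}. Comparing characters through very regular elements and an $L^2$-estimate goes back to Henniart; see~\cite{CO}. Passing to an unramified extension of large prime degree is a device used in~\cite{Cot}.

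\subsection{Anisotropic tori in adjoint groups}
\label{sub:adjoint}
Suppose that $\ul G$ is adjoint and $\ul T$ is anisotropic. For each $c\in H^1(F,\ul T)$ we have $\ul T\subset\ul G_c$, and $\A(T)$ is a single vertex of $\B(G_c)$. Let $K_c\subset G_c$ be its parahoric subgroup.

Let $X$ be the disjoint union, over $b\in H^1(F,\ul G)$, of the sets of strongly regular elliptic conjugacy classes in $G_b$. Suppose $\gamma\in X$ has centralizer $\ul S$. Twisting by $a\in H^1(F,\ul S)$ gives an element $\gamma_a\in X$, and $a\mapsto\gamma_a$ is a bijection onto the fiber of $\chi\colon X\to\cc$ through $\gamma$. By Tate--Nakayama duality, $H^1(F,\ul S)$ is the finite group of Galois coinvariants of $X_*(\ul S)$. Thus $\gamma_\lambda$ makes sense for $\lambda\in X_*(\ul S)$. We give $X$ the elliptic measure $d\gamma$. Near $\gamma$ this is $|D(s)|\,ds$, where $D$ is the Weyl discriminant and $ds$ is the Haar measure of mass one on $S$.

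For a class function $f$ on $K_c$, extended by zero, put
$$
O_cf(\gamma)=\sum_{g\in G_c/K_c}f(g^{-1}\gamma g)
$$
if $\gamma$ is a class in $G_c$, and $O_cf(\gamma)=0$ otherwise. The sum is finite. By the Weyl integration formula, $O_cf\,d\gamma$ is the image on $X$ of the elliptic part of $[f]$. Put
$$
\Sigma(\gamma,c)=\sum_{a\in H^1(F,\ul S)}O_cQ_\fT(\gamma_a).
$$

\begin{lem}
\label{lem:adjoint}
The integer $\Sigma(\gamma,c)$ does not depend on $c$.
\end{lem}

\begin{proof}
Let $\mathcal R\subset L^2(X)$ be the group generated by the restrictions of the irreducible characters of the groups $G_b$. The squared norm of an element of $\mathcal R$ is an Euler--Poincar\'e pairing \cite[Theorem~III.4.21]{SS}, and hence an integer.

Fix a faithful representation $V$ of the dual group, with weight multiplicities $v(\lambda)$, and define
$$
(\mathcal Hf)(\gamma)=\sum_{\lambda\in X_*(\ul S)}v(\lambda)f(\gamma_\lambda).
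$$
This operator acts along the fibers of $\chi$, and its norm is at most $\dim V$. It preserves $\mathcal R$, by the theorem of Hansen, Kaletha and Weinstein \cite[Theorem~6.5.2]{HKW}. That theorem says that the operator attached to an irreducible $V$ sends the character of a representation of finite length, up to sign, to the character of a virtual representation of finite length, namely one realized in the cohomology of a space of local shtukas.

\emph{First suppose that $q$ is large.} Here and in the estimates below, the constants depend only on the absolute root system and on $V$. No nontrivial element of the absolute Weyl group fixes $\ul T^\ur$ pointwise. Therefore the proportion of elements of $\fT$ that fail to be strongly regular in $\ul G$ is $O(1/q)$. For the same reason, there is a character $\theta$ of $\fT$ with trivial stabilizer in the group of $F$-points of the Weyl group of $\ul T$. Put $f_c=O_cR_\fT\theta$ and $n=[T:T_0]$. The index $n$ is bounded in terms of the root system.

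One of $\pm R_\fT\theta$ is an irreducible cuspidal representation $\rho$. So $\ind_{K_c}^{G_c}\rho$ is a finite sum of supercuspidal representations \cite[Proposition~6.6]{MP2}, and its character on $X$ is $\pm f_c$. Thus $f_c\in\mathcal R$, and $\|f_c\|^2$ is the dimension of the commuting algebra of $\ind_{K_c}^{G_c}\rho$. This is the number of cosets of $K_c$ in the stabilizer of the vertex that fix $\rho$. By the orthogonality relations for $R_\fT\theta$ and \S\ref{sub:tori}, such a coset has a representative that normalizes $\ul T$ and fixes $\theta$. That representative lies in $T$. Hence $\|f_c\|^2=n$.

Let $T_0'$ be the set of $t\in T_0$ with $t_s$ strongly regular, and let $X'=\chi^{-1}(\chi(T_0'))\subset X$. Apply Lemma~\ref{lem:descent}, with $E=F$, to each term of~\eqref{eq:R}. Only the strongly regular elements of $\fT$ contribute on $X'$, and for these $\ul C=\ul T$. So the image of $[R_\fT\theta]$ on $X'$ is the image of $[\theta]|_{T_0'}$. As $|D|=1$ on $T_0'$, we obtain
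\begin{equation}
\label{eq:vreg}
f_c(\gamma)=n\sum_{t\in T_0',\ t_c=\gamma}\theta(t)\qquad(\gamma\in X'),
\end{equation}
where $t_c$ is the class of $t$ in $G_c$. Consequently
$$
\int_{X'}|f_c|^2\,d\gamma
=n\sum_{w\in N_{G_c}(T)/T}\int_{T_0'}\theta(t)\overline{\theta({}^wt)}\,dt=n+O(1/q).
$$
It follows that the restriction of $f_c$ to $X\smallsetminus X'$ has norm $O(q^{-1/2})$.

Now consider
$$
\Psi=\mathcal Hf_c-\sum_{\lambda\in X_*(\ul T)}v(\lambda)f_{c-\lambda}\in\mathcal R .
$$
Since $(t_a)_\lambda=t_{a+\lambda}$, formula~\eqref{eq:vreg} shows that $\Psi$ vanishes on $X'$. Since $X'$ is a union of fibers of $\chi$, we get $\|\Psi\|=O(q^{-1/2})$. But $\|\Psi\|^2$ is an integer, and $\Psi$ is locally constant. So $\Psi=0$ once $q$ is large.

On topologically unipotent classes we have $f_c=O_cQ_\fT$, and on all other classes $O_cQ_\fT$ vanishes. Summing the identity $\Psi=0$ over a fiber of $\chi$ therefore gives
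$$
\dim V\cdot\Sigma(\gamma,c)=\sum_\lambda v(\lambda)\,\Sigma(\gamma,c-\lambda).
$$
If $\Sigma(\gamma,\cdot)$ is maximal at $c$, then it is maximal at $c-\lambda$ for every weight $\lambda$ of $V$. These weights generate the finite group $H^1(F,\ul T)$, so $\Sigma(\gamma,\cdot)$ is constant.

\emph{Now let $q$ be arbitrary.} Fix $\gamma$. Let $F_l/F$ be the unramified extension of large prime degree $l$, with residue field $k_l$. The tori $\ul T$ and $\ul S$ remain anisotropic over $F_l$. For each of $\ul T$, $\ul S$ and $\ul G$, the sets $H^1(F,\cdot)$ and $H^1(F_l,\cdot)$ are the same finite group of coinvariants, and restriction is multiplication by $l$. So restriction is bijective.

Consider the finite sum that defines $O_cQ_\fT(\gamma_a)$ over $F_l$. The group $\Gal(F_l/F)$ permutes its terms without changing their values. Modulo $l$, we may keep only the fixed cosets. By Lang's theorem, these are the cosets in $G_c/K_c$. At a unipotent $k$-point, the Green functions over $k_l$ and over $k$ are congruent modulo $l$, provided that $l$ does not divide the order of the group of $k_l$-points~\cite{Gec}. That order is congruent modulo $l$ to the order of the group of $k$-points, so the proviso holds for large $l$.

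Thus $\Sigma(\gamma,c)$ is congruent modulo $l$ to its analogue over $F_l$, which is independent of $c$ by the first part of the proof. Since this holds for infinitely many $l$, the lemma follows.
\end{proof}

\subsection{Elliptic tori}
\label{sub:elliptic}
We prove Proposition~\ref{prop:green} for arbitrary $\ul G$ when $\ul T$ is elliptic. In this case $x$ maps to a vertex of the reduced building, and $Q_\fT$ is a cuspidal function on $\fG_x$. Its inflation thus has vanishing constant terms along all proper parabolic subgroups, and so its orbital integrals vanish at non-elliptic regular elements. The same holds for $G_z$. Both measures have mass one, so it is enough to show that their stable orbital integrals on elliptic classes are proportional.

Let $\gamma$ be elliptic, with centralizer $\ul S$. Discarding a set of measure zero, we assume that $\gamma$ and its image $\gamma_\ad$ in the adjoint group are strongly regular. Both stable orbital integrals vanish unless $\gamma$ is topologically unipotent and lies in the kernel of the Kottwitz homomorphism. These conditions depend only on $\chi(\gamma)$, so assume them.

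A stable conjugate of $\gamma$ then lies in $G_x$ if and only if its image lies in $G_{\ad,x}$, since each condition says that it fixes the vertex. Green functions depend only on the adjoint group. Moreover, the stable orbital integral is an integral over
$$
(\ul G/\ul S)(F)=(\ul G_\ad/\ul S_\ad)(F).
$$
So the stable orbital integrals for $G$ and $G_z$ are $\Sigma(\gamma_\ad,0)$ and $\Sigma(\gamma_\ad,z)$, multiplied by a common normalizing factor and by constants independent of $\gamma$. Now apply Lemma~\ref{lem:adjoint}.

\subsection{Arbitrary tori}
We use the following consequence of \cite[Theorems~6.1 and~6.2]{Art}. (The fundamental lemma and the transfer theorem assumed there are now known.) Let $\mathcal S$ be the space of functions $\Phi$ on the strongly regular part of $\cc$ such that $\Phi\circ\chi$ is a linear combination of tempered characters on the quasisplit inner form of $G$. Then $\Phi\circ\chi$ is such a combination on every inner form. Moreover, two locally constant, compactly supported measures on inner forms match as soon as they give the same integral to every $\Phi\in\mathcal S$.

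Let $\ul M$ be the centralizer of the maximal split subtorus of $\ul T$, so that $\ul T$ is elliptic in $\ul M$. Choose an $F$-cocharacter $\lambda$ of $\ul T$ with centralizer $\ul M$. Put $a=\lambda(\varpi)$, where $\varpi$ is a uniformizer, and let $MN$ be the parabolic subgroup whose radical $N$ is contracted by $a$. The same definitions apply to $\ul G_z$.

Fix $\Phi\in\mathcal S$, and put $\Theta=\Phi\circ\chi$ on $G$. Let $\Theta_N$ be the corresponding combination of characters of unnormalized Jacquet modules. The function $\Lambda_1$ on $\fG_x$ is Harish-Chandra induced from the function $\Lambda_1$ on $\fM_x$. By \cite[Proposition~6.7]{MP2}, the Harish-Chandra restriction of the $G_{x+}$-fixed vectors of an admissible representation is the space of $M_{x+}$-fixed vectors of its Jacquet module. Hence
$$
\int\Theta\,d\nu_T^G=I(0),\qquad\text{where}\quad
I(j)=\int\Theta_N(a^jm)\,d\nu_T^M(m).
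$$
Since $a$ is central in $M$, the function $I(j)$ is a linear combination of exponentials $\omega^j$ with $\omega\ne0$. It is therefore determined by its values at $j\ge1$.

For $j\ge1$, Casselman's theorem~\cite{Cas} gives $\Theta_N(a^jm)=\Phi(\chi(a^jm))$ for almost all $m\in M_x$. The right side depends only on the image of $m$ in $\cc_M$. By \S\ref{sub:elliptic}, applied to $\ul M$, the values $I(j)$ for $j\ge1$ are the same for $G$ and for $G_z$. Hence so is $I(0)$. This completes the proof of Proposition~\ref{prop:green}.
\qed

\section{Explicit base change for Deligne--Lusztig functions}
\label{sec:bc}

Let $\ul T$ and $x$ be as in \S\ref{sub:tori}.

\begin{prop}
\label{prop:transfer}
For $t\in\wt\fT$, the function $\Lambda_{t\eps}$ on $\wt G_x\eps$ matches the function $\Lambda_{\N t}$ on $G_x$.
\end{prop}

\begin{proof}
Put $s=\N t$ and $\ul H=(\ul G^s)^\circ$. The map $h\mapsto sh$ induces a map $\iota\colon\cc_H\to\cc_G$. By Lemma~\ref{lem:descent} with $E=F$,
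\begin{equation}
\label{eq:untwisted}
\chi_*[\Lambda_s]=\iota_*\chi_*\nu_T^H .
\end{equation}

Write $\eps=\eps_s\eps_u$, and let $d_s$ and $d_u$ be the orders of the two factors. Let $E'$ and $F'$ be the fixed fields of $\eps_u$ and $\eps_s$, so that $E=E'\otimes_FF'$. Since $E/F$ is tame, $F'/F$ is unramified of degree $d_u$, and $\eps_u$ acts on $F'$ as the Frobenius automorphism.

Put $\tau=t\eps$. The group $\wt\fT$ has order prime to $p$. So after conjugating by $\wt\fT$, which changes neither $\Lambda_\tau$ nor $s$, we may assume that $\tau_u=\eps_u$. Then $\tau_s=t'\eps_s$ with $t'\in\ul T(E')$. The element $s'=\tau_s^{d_s}\in T$ has order prime to $p$ and satisfies $s'^{\,d_u}=s$. Thus $s$ and $s'$ generate the same group.

Let $\ul J$ be the connected centralizer of $\tau_s$ in $R_{E'/F}\ul G$. Over $E'$, projection onto one factor identifies $\ul J$ with $(\ul G^{s'})^\circ=\ul H$. Under this identification, $\ul J$ is the twist of $\ul H$ by the cocycle $\eps_s\mapsto t'$. This is a cocycle in $\ul T$ modulo the center of $\ul H$, because the norm $s'$ of $t'$ is central in $\ul H$. So Proposition~\ref{prop:green} gives
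\begin{equation}
\label{eq:inner}
\chi_*\nu_T^J=\chi_*\nu_T^H\qquad\text{on }\cc_J=\cc_H .
\end{equation}

The connected centralizer of $\tau_s$ in $\wt{\ul G}$ is $\ul C=R_{F'/F}\ul J$. By Lemma~\ref{lem:descent}, $\tilde\chi_*[\Lambda_\tau]$ is the image of the measure $[\Lambda^{\fC_x}_{\eps_u}]$ on $C_x\eps_u$ under
$$
\eta\longmapsto\chi\bigl((\tau_s\eta)^d\bigr)=\chi\bigl(s\cdot(\eta^{d_u})^{d_s}\bigr).
$$

We claim that $\Lambda^{\fC_x}_{\eps_u}=\Lambda_1^{\fJ_x}\circ\Sh$. Both sides vanish off the $p$-elements. Let $\eta$ be a $p$-element, and let $\fT'\subset\fC_x$ be the group of points of $\ul\fT$ over the residue field of $F'$. By Lemma~\ref{lem:char}, only the $p$-elements of $\fT'\eps_u$ contribute to the sum~\eqref{eq:R} that defines $(R_{\fT'\eps_u}1)(\eta)$. These are the $|\fT'|/|\fT|$ conjugates of $\eps_u$. Therefore
$$
\Lambda^{\fC_x}_{\eps_u}(\eta)=|\fT|\,(R_{\fT'\eps_u}1)(\eta)=|\fT|\,Q_\fT(\Sh\,\eta),
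$$
where the second equality is Proposition~\ref{prop:shintani}. This proves the claim. (It is trivial if $d_u=1$.)

By the claim and Lemma~\ref{lem:kottwitz}, the map $\eta\mapsto\chi(\eta^{d_u})\in\cc_J$ carries $[\Lambda^{\fC_x}_{\eps_u}]$ to $\chi_*\nu_T^J$. Finally, the map $u\mapsto u^{d_s}$ preserves $\nu_T^J$. Indeed, it permutes the $p$-elements of each finite quotient of $J_x$, and $Q_\fT(u^{d_s})=Q_\fT(u)$ because the virtual character $R_\fT1$ has integer values. We conclude that
$$
\tilde\chi_*[\Lambda_\tau]=\iota_*\chi_*\nu_T^J .
$$
Now compare this with \eqref{eq:untwisted} and~\eqref{eq:inner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By \S\ref{sub:tori}, the torus $\ul\fT$ comes from a maximally unramified torus $\ul T$ with $x\in\A(T)$. By \eqref{eq:R} and Proposition~\ref{prop:transfer}, $R_{\wt\fT\eps}\tilde\theta$ matches
$$
\frac1{|\wt\fT|}\sum_{t\in\wt\fT}\tilde\theta(t)\sum_\theta\overline{\theta(\N t)}\,R_\fT\theta
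=\sum_{\theta\circ\N=\tilde\theta}R_\fT\theta .
\qedhere
$$
\end{proof}

\begin{cor}
\label{cor:unit}
Suppose that $x$ is hyperspecial, and let $e$ be the ramification degree of $E/F$. Then the constant function $1$ on $\wt G_x\eps$ matches the function
$$
\sum_{\ul\fT}\frac{1}{|W(\fT)|}\sum_{\theta^e=1}R_\fT\theta
$$
on $G_x$. Here $\ul\fT$ runs over the conjugacy classes of maximal $k$-tori of $\ul\fG_x$, and $W(\fT)$ is the rational Weyl group of $\ul\fT$.
\end{cor}

\begin{proof}
Let $k_E$ be the residue field of $E$. Then $\wt\fG_x=\ul\fG_x(k_E)$, and $\eps$ acts on it as the Frobenius automorphism. The map $\N$ is the $e$th power of the surjective norm $\ul\fT(k_E)\to\fT$, so $\theta\circ\N=1$ if and only if $\theta^e=1$. We have $1=\sum|W(\fT)|^{-1}R_\fT1$ by \cite[(7.14.1)]{DL}. Hence $1=\sum|W(\fT)|^{-1}R_{\wt\fT\eps}1$ by Proposition~\ref{prop:shintani}. Now apply Theorem~\ref{thm:transfer}.
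\end{proof}

For $e=1$ the displayed function is $1$, and we recover the theorem of~\cite{Kot}.

\section{Compatibility of base change and $K$-types}
\label{sec:types}

Throughout this section, $\wt\Theta$ is a base change of $\Theta=\sum a_\pi\Theta_\pi$. Let $\Theta_x$ be the corresponding combination of the characters of $\fG_x$ on the spaces $\pi^{G_{x+}}$. Define the function $\wt\Theta_x$ on $\wt\fG_x\eps$ in the same way. Inner products on a coset, like those on a group, are averages.

\subsection{Types of depth zero}
Integrating $\Theta$ and $\wt\Theta$ against the complex conjugates of the functions in Theorem~\ref{thm:transfer} gives an exact formula. It needs no assumption on the coefficients $a_\pi$.

\begin{prop}
\label{prop:mult}
For every maximal torus $\ul\fT$ of $\ul\fG_x$ and every $\eps$-invariant character $\tilde\theta$ of $\wt\fT$,
$$
\langle\wt\Theta_x,R_{\wt\fT\eps}\tilde\theta\rangle
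=\sum_{\theta\circ\N=\tilde\theta}\langle\Theta_x,R_\fT\theta\rangle .
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal P$ be the set of pairs $(\fT,\theta)$ in $\fG_x$ such that $(\wt\fT,\theta\circ\N)$ belongs to the series $\ell(\sigma)$. By \S\ref{sub:lifting}, $\mathcal P$ is the set of all pairs belonging to a certain union $\mathcal E$ of rational series of $\fG_x$, and $\sigma\in\mathcal E$.

The character of the regular representation of $\fG_x$ is $\sum_{(\fT,\theta)}c_\fT R_\fT\theta$, where the constants $c_\fT=\pm|\fG_x|_p^{-1}$ do not depend on $\theta$ \cite[7.5]{DL}. Project this expression onto $\mathcal E$, and pair it with $\Theta_x$. We get
$$
\sum_{(\fT,\theta)\in\mathcal P}c_\fT\langle\Theta_x,R_\fT\theta\rangle
=\sum_{\pi\in\Pi}a_\pi\dim(\pi^{G_{x+}})_{\mathcal E},
$$
where the subscript denotes the sum of the constituents that lie in $\mathcal E$. The right side is positive, since all $a_\pi>0$ and $\sigma$ occurs in some $\pi$.

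Group the terms on the left according to $(\fT,\theta\circ\N)$, and apply Proposition~\ref{prop:mult}. We find a pair $(\wt\fT,\tilde\theta)$ belonging to $\ell(\sigma)$ with $\langle\wt\Theta_x,R_{\wt\fT\eps}\tilde\theta\rangle\ne0$. This inner product is a linear combination of the traces of $\eps$ on the spaces
$$
\operatorname{Hom}_{\wt\fG_x}\bigl(H^i_c(Y)_{\tilde\theta},\ \tilde\pi^{\wt G_{x+}}\bigr),
\qquad\tilde\pi\in\wt\Pi .
$$
So one of these spaces is nonzero. By \S\ref{sub:DL}, every constituent of $H^i_c(Y)_{\tilde\theta}$ lies in $\ell(\sigma)$.
\end{proof}

If $E/F$ is unramified, Lemma~\ref{lem:kottwitz} gives more, namely $\wt\Theta_x=\Theta_x\circ\Sh$. So whenever $\sigma$ has a Shintani lift, that lift can be taken as $\tilde\sigma$. This is the statement proposed in \cite[Conjecture~1.1]{AL2}, and it needs only Kottwitz's argument.

\subsection{Non-tempered packets}
\label{sub:nontempered}
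The conclusion of Theorem~\ref{thm:main} depends only on the inertial support of $\tilde\pi$. To see this, suppose that $\tilde\pi$ contains $(\wt G_x,\infl(\tilde\sigma))$. The cuspidal support of $\tilde\sigma$ gives a parahoric subgroup $\wt G_y\subset\wt G_x$ and a cuspidal representation $\rho$ of $\wt\fG_y$ that occurs in $\tilde\pi$. By \cite[Theorem~6.11]{MP2}, every irreducible representation with the same inertial support also contains $\rho$. It therefore contains a member of the Harish-Chandra series of $\tilde\sigma$, and that series lies in $\ell(\sigma)$.

The base change of a non-tempered $L$-packet is defined through the Langlands classification, starting from the character identity for a tempered packet of a Levi subgroup. That identity is preserved by unramified twisting and by parabolic induction. So Theorem~\ref{thm:main} applies to the sets of constituents of the standard modules. By the previous paragraph, its conclusion passes to the Langlands quotients.

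\subsection{Types of positive depth}
\label{sub:positive}
Suppose here that $\ul G$ splits over a tame extension. Index the Moy--Prasad filtrations over $E$ by the valuation that extends the one on $F$. For $r>0$, the norm defines a homomorphism $\N\colon\wt G_{x,r}/\wt G_{x,r+}\to G_{x,r}/G_{x,r+}$.

\begin{prop}
Under the hypotheses of Theorem~\ref{thm:main}, suppose that $\pi\in\Pi$ contains an unrefined minimal $K$-type $(G_{x,r},\psi)$ with $r>0$. Then some $\tilde\pi\in\wt\Pi$ contains the unrefined minimal $K$-type $(\wt G_{x,r},\psi\circ\N)$. In particular, $\tilde\pi$ has depth $r$.
\end{prop}

\begin{proof}
Keep the notation $F'$, $d_s$, $\eps_s$, $\eps_u$ of \S\ref{sec:bc}. The group $\wt G_{x,r}$ is pro-$p$, and its group of $\eps_s$-fixed points is $\ul G(F')_{x,r}$. As in Lemma~\ref{lem:descent}, the average of an invariant function over $\wt G_{x,r}\eps$ equals its average over $\eps_s\,\ul G(F')_{x,r}\,\eps_u$. On this subset, $\psi\circ\N$ is $\psi^{d_s}\circ\Sh$. By Lemma~\ref{lem:kottwitz}, applied to the smooth model attached to $G_{x,r}$, the measure $[\psi\circ\N]$ thus matches the image of $[\psi^{d_s}]$ under $u\mapsto u^{d_s}$. That image is $[\psi]$. Hence the twisted multiplicity of $\psi\circ\N$ in $\wt\Theta$ equals the multiplicity of $\psi$ in $\Theta$, which is positive.

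Because $E/F$ is tame, $\psi$ and $\psi\circ\N$ are represented by the same element $X\in\mathfrak g^*_{x,-r}$. By~\cite{AD}, $\psi\circ\N$ is degenerate if and only if $X\in\wt{\mathfrak g}^*_{y,r'}$ for some $y\in\B(\wt G)$ and some $r'>-r$. For fixed $r'$, the set of such $y$ is closed, convex and $\eps$-stable. If it were nonempty, it would meet $\B(G)$, and $\psi$ would be degenerate. So $\psi\circ\N$ is nondegenerate, and $\tilde\pi$ has depth $r$ by \cite[Theorem~5.2]{MP1}.
\end{proof}

\section{On Shintani descent of Deligne--Lusztig characters}
\label{sec:shintani}

Let $\ul\fJ$ be a connected reductive $k$-group with maximal $k$-torus $\ul\fT$, and let $k'/k$ have degree $m$. In this section a tilde denotes restriction of scalars from $k'$ to $k$, and $\eps$ is the Frobenius automorphism of $k'$. Results of the following kind are due to Digne~\cite{Dig}. We need the case where $p$ divides $m$, with no condition on $p$, so we include a proof. It is based on the point counts of~\cite{DM1}.

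\begin{prop}
\label{prop:shintani}
We have $R_{\wt\fT\eps}1=(R_\fT1)\circ\Sh$.
\end{prop}

\begin{proof}
The group $\ul\fJ(\bar k)\rtimes\langle\Fr\rangle$ acts on the set $\mathcal F$ of Borel subgroups of $\ul\fJ$. Write $A\xrightarrow{w}A'$ if $A$ and $A'$ are in relative position $w\in W$, where $W$ is the Weyl group.

Over $\bar k$, the group $\wt{\ul\fJ}$ is a product of copies of $\ul\fJ$ indexed by $\mathbb Z/m$. Its Frobenius map is $(g_i)\mapsto(\Fr(g_{i-1}))$, the automorphism $\eps$ is $(g_i)\mapsto(g_{i+1})$, and an element $\delta\in\ul\fJ(k')$ is $(\Fr^i(\delta))$. An $\eps$-stable Borel subgroup has the same component in each factor. So, for a suitable $w$, the functions $R_\fT1$ and $R_{\wt\fT\eps}1$ are the Lefschetz numbers on
$$
X_w=\{A:A\xrightarrow{w}\Fr A\}
\quad\text{and}\quad
\wt X_w=\{(A_i):A_i\xrightarrow{w}\Fr A_{i-1}\text{ for all }i\}.
$$

Write $\delta=y^{-1}\Fr(y)$, so that $g=\Fr^m(y)y^{-1}\in\fJ$ represents $\Sh(\delta\eps)$. Let $n$ run over the positive multiples of a sufficiently divisible integer $n_0$. In particular, $n$ is even and divisible by $m$ and by the order of $g$, and $\Fr^n$ fixes $y$ and acts trivially on $W$. Put $v=g\Fr^{mn}$, and
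$$
N_j=\#\{A\in\mathcal F^v:A\xrightarrow{w}\Fr^jA\}.
$$
Then $g\Fr^{mn}$ has $N_1$ fixed points on $X_w$.

We claim that $\delta\eps\Fr^n$ has $N_{n+1}$ fixed points on $\wt X_w$. Put $u=\delta\Fr^{n+1}$, and $A_i'=\Fr^{-i}A_i$ for $i\in\mathbb Z$. The fixed point condition reads $A'_i=uA'_{i+1}$, so a fixed point is determined by $A'_0$. The periodicity of $(A_i)$ then reads $u^m\Fr^{-m}A_0'=A_0'$. Since $\Fr^n$ acts trivially on $W$, the conditions on relative position reduce to $A'_0\xrightarrow{w}uA'_0$. Conjugation by $y$ carries $u$ to $\Fr^{n+1}$ and $u^m\Fr^{-m}$ to $v$. This proves the claim.

Next we show that $N_{n+1}=N_1$. The Iwahori--Hecke algebra of $W$ with parameter $q^{mn}$ acts on $\mathbb Q[\mathcal F^v]$, and $N_j=\tr(T_w\Fr^j)$. The parameter is a square, so this algebra is isomorphic to $\mathbb Q[W]$, compatibly with $\Fr$. Moreover, each $\Fr$-stable simple module $U$ is absolutely simple and carries a rational operator $\Fr_U$ of finite order that induces $\Fr$ on the algebra \cite[3.2, 3.3]{Lus}. The order of $\Fr_U$ does not depend on $n$, so we may assume that it divides $n_0$.

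Only the $\Fr$-stable isotypic components contribute to $N_1$ and $N_{n+1}$. On such a component, $\Fr$ acts as $\Fr_U\otimes\Fr'_U$, where $\Fr'_U$ is a rational operator on the multiplicity space. On $\mathcal F^v$ we have $\Fr^{mn}=g^{-1}$. So $\Fr'_U$ has finite order, and every prime dividing that order divides $n$. Hence $\Fr'_U$ and its $(n+1)$st power have Galois conjugate traces. These traces are rational, so they are equal. Since also $\Fr_U^{n+1}=\Fr_U$, we get $N_{n+1}=N_1$.

By the Grothendieck--Lefschetz formula, each of the two fixed point counts has the form $\sum c_i\omega_i^{n/n_0}$ with $\omega_i\neq0$. The values of these two expressions at $n=0$ are $(R_\fT1)(g)$ and $(R_{\wt\fT\eps}1)(\delta\eps)$. The expressions agree at all positive multiples of $n_0$, so they agree at $n=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
J.~D. Adler, S.~DeBacker, Some applications of Bruhat--Tits theory to harmonic analysis on the Lie algebra of a reductive $p$-adic group, Michigan Math. J. 50 (2002) 263--286.

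\bibitem{AL1}
J.~D. Adler, J.~M. Lansky, Depth-zero base change for unramified $U(2,1)$, J. Number Theory 114 (2005) 324--360.

\bibitem{AL2}
J.~D. Adler, J.~M. Lansky, Depth-zero base change for ramified $U(2,1)$, Trans. Amer. Math. Soc. 362 (2010) 5569--5599; arXiv:0807.1528.

\bibitem{AL3}
J.~D. Adler, J.~M. Lansky, Lifting representations of finite reductive groups I: semisimple conjugacy classes, Canad. J. Math. 66 (2014) 1201--1224.

\bibitem{Art}
J.~Arthur, On local character relations, Selecta Math. 2 (1996) 501--579.

\bibitem{BR}
C.~Bonnaf\'e, R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. IHES 97 (2003) 1--59.

\bibitem{Cas}
W.~Casselman, Characters and Jacquet modules, Math. Ann. 230 (1977) 101--105.

\bibitem{CO}
C.~Chan, M.~Oi, Green functions for positive-depth Deligne--Lusztig induction, arXiv:2506.04449.

\bibitem{Clo}
L.~Clozel, Characters of non-connected, reductive $p$-adic groups, Canad. J. Math. 39 (1987) 149--167.

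\bibitem{Cot}
S.~Cotner, Modular functoriality for finite groups, arXiv:2609.17060.

\bibitem{CF}
S.~Cotner, T.~Feng, Local Langlands functoriality for Yu's supercuspidals I: Kaletha's parametrization, arXiv:2609.16381.

\bibitem{DeB}
S.~DeBacker, Parameterizing conjugacy classes of maximal unramified tori via Bruhat--Tits theory, Michigan Math. J. 54 (2006) 157--178.

\bibitem{DR}
S.~DeBacker, M.~Reeder, Depth-zero supercuspidal $L$-packets and their stability, Ann. of Math. 169 (2009) 795--901.

\bibitem{DL}
P.~Deligne, G.~Lusztig, Representations of reductive groups over finite fields, Ann. of Math. 103 (1976) 103--161.

\bibitem{Dig}
F.~Digne, Descente de Shintani et restriction des scalaires, J. London Math. Soc. 59 (1999) 867--880.

\bibitem{DM1}
F.~Digne, J.~Michel, Fonctions $L$ des vari\'et\'es de Deligne--Lusztig et descente de Shintani, M\'em. Soc. Math. France 20 (1985).

\bibitem{DM2}
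F.~Digne, J.~Michel, Groupes r\'eductifs non connexes, Ann. Sci. \'Ecole Norm. Sup. 27 (1994) 345--406.

\bibitem{Fu}
C.~Fu, Stability of elliptic Fargues--Scholze $L$-packets, arXiv:2501.00652.

\bibitem{Gec}
M.~Geck, Green functions and Glauberman degree-divisibility, Ann. of Math. 192 (2020) 229--249.

\bibitem{Hai}
T.~Haines, Base change for Bernstein centers of depth zero principal series blocks, Ann. Sci. \'Ecole Norm. Sup. 45 (2012) 681--718.

\bibitem{HKW}
D.~Hansen, T.~Kaletha, J.~Weinstein, On the Kottwitz conjecture for local shtuka spaces, Forum Math. Pi 10 (2022) e13.

\bibitem{KP}
T.~Kaletha, G.~Prasad, Bruhat--Tits Theory: A New Approach, Cambridge University Press, 2023.

\bibitem{KV}
D.~Kazhdan, Y.~Varshavsky, On endoscopic transfer of Deligne--Lusztig functions, Duke Math. J. 161 (2012) 675--732.

\bibitem{Kot}
R.~Kottwitz, Base change for unit elements of Hecke algebras, Compositio Math. 60 (1986) 237--250.

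\bibitem{Li}
S.~Li, Base change fundamental lemma for Bernstein centers of principal series blocks, arXiv:2602.12336.

\bibitem{LS}
J.~Lust, S.~Stevens, On depth zero $L$-packets for classical groups, Proc. London Math. Soc. 121 (2020) 1083--1120.

\bibitem{Lus}
G.~Lusztig, Characters of Reductive Groups over a Finite Field, Annals of Math. Studies 107, Princeton University Press, 1984.

\bibitem{MP1}
A.~Moy, G.~Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994) 393--408.

\bibitem{MP2}
A.~Moy, G.~Prasad, Jacquet functors and unrefined minimal $K$-types, Comment. Math. Helv. 71 (1996) 98--121.

\bibitem{Oi}
M.~Oi, Twisted endoscopic character relation for toral supercuspidal $L$-packets of classical groups, arXiv:2603.15113.

\bibitem{Pra}
G.~Prasad, Finite group actions on reductive groups and buildings and tamely-ramified descent in Bruhat--Tits theory, Amer. J. Math. 142 (2020) 1239--1267.

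\bibitem{SS}
P.~Schneider, U.~Stuhler, Representation theory and sheaves on the Bruhat--Tits building, Publ. Math. IHES 85 (1997) 97--191.

\bibitem{Wal}
J.-L. Waldspurger, Repr\'esentations et quasi-caract\`eres de niveau $0$; endoscopie, J. \'Ec. polytech. Math. 8 (2021) 193--278.

\end{thebibliography}
\end{document}
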